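\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\les}{\lesssim}
\newcommand{\g}{\mathbf g}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\D}{\mathbf D}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\kh}{\hat k}
\newcommand{\nab}{\nabla}
\newcommand{\pr}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\Si}{\Sigma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[A breakdown criterion]{A breakdown criterion in General Relativity
with no condition on the lapse}
\author{Claude}
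\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a vacuum space-time with a constant mean curvature foliation can
be continued as long as $\int\|n\kh\|_{L^\infty}dt$ is finite, where $n$ is the
lapse and $\kh$ is the traceless part of the second fundamental form $k$. In
particular it suffices that $\|k\|_{L^\infty}$ be integrable in time. The data
may be large, and neither a bound on $\nab n$ nor a lower bound on $n$ is
assumed. This answers a question of Klainerman and Rodnianski. We also treat
asymptotically flat maximal foliations.
\end{abstract}
\maketitle

\section{Introduction}

We ask which geometric quantity must become infinite when a smooth solution of
the vacuum Einstein equations
\[
\R_{\alpha\beta}(\g)=0
\]
ceases to exist. Consider a globally hyperbolic region
$\MM_*=\bigcup_{t\in[t_0,t_*)}\Si_t$ foliated by space-like leaves. Write $\T$
for the future unit normal, $g$ for the induced metric, and
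\[
n=\big(-\g(\D t,\D t)\big)^{-1/2},\qquad k(X,Y)=-\g(\D_X\T,Y),\qquad
\kh=k-\tfrac13(\tr k)g .
\]
Until Section \ref{sec:max} the leaves are compact, connected and orientable, and
have constant mean curvature (CMC)
\[
\tr k=t,\qquad t_0\le t<t_*<0 .
\]
After scaling $\g$ we may take $t_0=-1$. The norm $\|F(t)\|_{L^p}$ is taken on
$\Si_t$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $(\MM_*,\g)$ be a smooth vacuum space-time with a CMC foliation as above. If
\begin{equation}\label{eq:crit}
\Lambda:=\int_{t_0}^{t_*}\|n\kh(t)\|_{L^\infty}\,dt<\infty ,
\end{equation}
then the space-time and its CMC foliation extend smoothly beyond $t_*$.
\end{theorem}

The maximum principle gives $n\le 3/t_*^2$. Hence, if the foliation breaks down
at $t_*<0$, then also
\[
\int_{t_0}^{t_*}\|k(t)\|_{L^\infty}\,dt=\infty .
\]
The tensor $-2n\kh$ is the velocity of the conformal class of $g(t)$. So
$2\Lambda$ is the length, in the uniform norm, of the path traced by the
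conformal structure. It does not change if $\g$ is rescaled or the leaves are
relabelled.

Theorem \ref{thm:main} rests on the following a priori estimate.

\begin{theorem}\label{thm:apriori}
Assume \eqref{eq:crit}. There is a constant $C_*$, depending only on $\Lambda$,
$t_*$, $\|\R(t_0)\|_{L^2}$ and the metric $g(t_0)$, such that for
$t_0\le t<t_*$,
\begin{gather}
\|\R(t)\|_{L^2}+\|n^{-1}(t)\|_{L^\infty}\le C_*,\label{eq:ap1}\\
\|k(t)\|_{L^\infty}+\|\nab\log n(t)\|_{L^\infty}
\le C_*\big(1+\|n\kh(t)\|_{L^\infty}\big).\label{eq:ap2}
\end{gather}
\end{theorem}

These results should be compared with the following earlier ones.

\medskip
{\bf 1.}\quad Anderson \cite{And} showed that the foliation continues while
$\|\R\|_{L^\infty}$ stays bounded. Klainerman and Rodnianski \cite{KR} replaced
this by a uniform bound on $\|k\|_{L^\infty}+\|\nab\log n\|_{L^\infty}$. At the
end of their introduction they proposed two refinements: to pass to an $L^2$
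norm in time, and to trade the term $\nab\log n$ for a pointwise bound on $n$.
Theorem \ref{thm:main} contains both, with $L^1$ in place of $L^2$ and without
the bound on $n$.

\medskip
{\bf 2.}\quad The strongest CMC criterion known to us is due to Wang. We use it
in the last step of our proof.

\begin{theorem}[{\cite[Theorem 1.1]{Wang}}]\label{thm:wang}
The space-time and its CMC foliation extend beyond any $t_*<0$ for which
$\int_{t_0}^{t_*}\big(\|k(t)\|_{L^\infty}+\|\nab\log n(t)\|_{L^\infty}\big)dt
<\infty$.
\end{theorem}

Parlongue \cite{Par} proved an $L^2_t$ criterion for maximal foliations, Shao
\cite{Shao} included matter fields, and Vazquez and Mondal \cite{VM} gave
another proof of the result of \cite{KR}. All of these criteria retain the
gradient of the lapse.

\medskip
{\bf 3.}\quad The bounded $L^2$ curvature theorem of Klainerman, Rodnianski and
Szeftel \cite{KRS} continues a maximal foliation for as long as the curvature is
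bounded in $L^2$ and the leaves do not collapse. To propagate the $L^2$ bound by
the Bel--Robinson identity, however, one needs control of $\nab n$.

\medskip
{\bf 4.}\quad The Beale--Kato--Majda criterion \cite{BKM} for the Euler
equations discards the part of $\nab v$ that is determined by an elliptic
equation, at the price of a logarithm of the energy. Our last step is modelled on
theirs. The difference is that the elliptic equation for $n$ is posed on the
unknown metric $g(t)$. Its gradient estimate depends on the harmonic radius, and
so on a \emph{power} of the energy. Parlongue \cite[\S1.2]{Par} pointed out this
circularity and expected that the hypothesis on $\nab n$ would have to be kept.

\medskip
We break the circle in four steps. Put $b=1+\|nk\|_{L^\infty}$, and work on a
slab where $\int b\,dt$ is small. There the metrics $g(t)$ are uniformly close to
Euclidean in fixed charts, but we have no control of their derivatives.

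\medskip
{\bf 1.}\quad The Hamiltonian constraint bounds the scalar curvature from below.
For an almost Euclidean metric this forces the scale invariant bound
$\int_{B_r}|k|^{3/2}\le Cr^{3/2}$. Thus $n$ differs from a harmonic function on
$B_r$ by $O(rb)$. Here we use Stern's identity \cite{Stern} along the level sets
of a Green's function, as in \cite{MW,AMO}. The stability of the resulting
integrals under $C^0$ perturbations, through Meyers' estimate, is an idea of
Mazurowski and Yao \cite{MY}.

\medskip
{\bf 2.}\quad Up to quadratic terms, $n\Ric-\nab^2n$ equals $\pr_tk$. We
therefore average Bochner's formula over a time interval of proper length $r$
and integrate by parts in time. This shows that $|\nab u|^2$ is almost
subharmonic at scale $r$ when $u$ is harmonic, with an error that does not
involve the curvature. Summing over scales gives a gradient estimate.

\medskip
{\bf 3.}\quad Along any causal curve, $|\nab\log n|$ is then controlled by a
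maximal function of $b/n$ in the parameter $\int n\,dt$. Since $n$ may be very
small in some places, this parameter depends on the curve. The weak type
inequality bounds $\int|\nab n|\,dt$ along the curve by a small multiple of the
logarithm of the energy.

\medskip
{\bf 4.}\quad The Bel--Robinson current is causal. Hence the energy estimate
needs $\nab n$ only along causal curves, and not in $L^1_tL^\infty_x$. This
closes the argument.

\medskip
Two questions remain. We do not prove the CMC conjecture, which would amount to
showing that \eqref{eq:crit} always holds. Also, Theorem \ref{thm:main} shows
that at a breakdown $(t_*-t)|\log(t_*-t)|^{1+\delta}\|n\kh(t)\|_{L^\infty}$ is
unbounded for every $\delta>0$. We do not know whether
$\limsup\,(t_*-t)\|n\kh(t)\|_{L^\infty}$ must be positive.

\section{Constant mean curvature foliations}\label{sec:cmc}

We identify the leaves with one manifold $\Si$ along the flow of $\T$, so that
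$\g=-n^2dt^2+g(t)$. With $R$ the scalar curvature of $g$, the equations are
\begin{gather}
\pr_tg_{ij}=-2nk_{ij},\qquad
\pr_tk_{ij}=-\nab_i\nab_jn+n\big(\Ric_{ij}+t\,k_{ij}-2k_{ia}k^a_j\big),
\label{eq:evol}\\
R=|k|^2-t^2,\qquad \dv k=0,\qquad \Delta n=|k|^2n-1 .\label{eq:constr}
\end{gather}
Assume \eqref{eq:crit} from now on. The letter $C$ denotes \emph{universal}
constants. We write $X\les Y$ when the constant may also depend on the data
listed in Theorem \ref{thm:apriori}. Set
\[
b(t)=1+\|nk(t)\|_{L^\infty},\qquad \EE(t)=1+\|\R(t)\|_{L^2}^2 .
\]
Since $|k|^2\ge t^2/3$, the maximum principle gives $n\le 3/t^2\les1$, and so
$\int_{t_0}^{t_*}b\,dt\les1$. From \eqref{eq:evol} and \eqref{eq:constr},
\begin{equation}\label{eq:basic}
|\pr_tg|\le 2b,\qquad |\Delta n|\le b|k|+1,\qquad
|n\Ric-\nab^2n-\pr_tk|\le Cb|k| .
\end{equation}
In particular all the metrics $g(t)$ are uniformly equivalent to $g(t_0)$. Their
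volumes and Sobolev constants are therefore $\les1$, and geodesic balls of radius
$r\le1$ have volume $\gtrsim r^3$. The standard $L^2$ estimates, recalled in the
Appendix, read
\begin{equation}\label{eq:L2}
\|\Ric\|_{L^2}^2+\|\nab k\|_{L^2}^2+\|k\|_{L^4}^4+\|k\|_{L^6}^2\les\EE .
\end{equation}

\subsection{Coordinates}
Let $\ep\le1/2$ be a small universal constant. It will be decreased finitely many
times in Sections \ref{sec:leaf} and \ref{sec:harm}. We write $B_r(y)$ for
Euclidean coordinate balls, and $B_r=B_r(0)$.

\begin{definition}
A metric is \emph{almost Euclidean} on a domain of $\mathbb R^3$ if
$e^{-\ep}\delta_{ij}\le g_{ij}\le e^{\ep}\delta_{ij}$ there. Let
$0<r_0\le\ep^{1/2}$. A leaf is \emph{$r_0$-flat} if each of its points is the
center of a chart onto $B_{r_0}$ in which $g$ is almost Euclidean. We call these
charts \emph{flat}. A slab $J\times\Si$, $J=[t_1,t_2]$, is \emph{$r_0$-flat} if
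$\int_Jb\,dt\le\ep$ and each point of $\Si$ is the center of one such chart that
is flat for all $t\in J$.
\end{definition}

We need the following theorem of Anderson and Petersen; see
\cite[Theorem 5.4]{Pet} and \cite[\S2.3]{KRS}.

\begin{theorem}\label{thm:harmonic}
Given $c_1,c_2,c_3>0$ there is $r_1>0$ with the following property. Suppose that
a complete $3$-manifold has $\|\Ric\|_{L^2}\le c_1$, and that its geodesic balls
of radius $r\le1$ have volume at least $c_2r^3$. Then each geodesic ball of
radius $r\le r_1$ carries harmonic coordinates in which
$(1+c_3)^{-1}\delta_{ij}\le g_{ij}\le(1+c_3)\delta_{ij}$ and
$r\int|\pr^2g_{ij}|^2\le c_3$.
\end{theorem}

\begin{corollary}\label{cor:flat}
There is a constant $c\gtrsim1$ such that, with $r(t)=c/\EE(t)$:
\begin{enumerate}
\item $\Si_t$ is $r(t)$-flat, with harmonic charts in which
$r(t)^{1/2}[g_{ij}]_{C^{1/2}}\le C$;
\item every slab with $\int_{t_1}^{t_2}b\,dt\le\ep/4$ is $r(t_1)$-flat.
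\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq:L2}, Theorem \ref{thm:harmonic} applies to $\EE(t)^2g(t)$ with
$c_1\les1$, $c_2\gtrsim1$ and $1+c_3=e^{\ep/2}$. Together with
$W^{2,2}\subset C^{1/2}$ this gives (1). Part (2) follows, because
$e^{-\ep/2}g(t_1)\le g(t)\le e^{\ep/2}g(t_1)$ on the slab.
\end{proof}

To \emph{rescale $r$ to $1$} means to replace $x,g,n,k$ by
$x/r,\ r^{-2}g,\ n/r,\ k/r$, keeping $t$ as a label. Then $|k|$ and $\tr k$ are
multiplied by $r$. The quantities $n|k|$, $|\nab n|$ and
$r^{-3/2}\int|k|^{3/2}$ are unchanged, and so are the first and third
inequalities in \eqref{eq:basic}.

\subsection{Elliptic estimates}
The following facts hold for smooth almost Euclidean metrics. The constants do
not depend on derivatives of the metric.

\smallskip
{\bf E1} (Littman--Stampacchia--Weinberger \cite{LSW}).\quad The Dirichlet
Green's function of $B_r$ satisfies $G(x,y)\le C_1|x-y|^{-1}$. Also
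$G(x,0)\ge C_1^{-1}|x|^{-1}$ for $|x|\le r/2$. Here $C_1\ge1$ is universal.

\smallskip
{\bf E2} (De Giorgi--Nash--Moser \cite[Ch.~8]{GT}).\quad There is a universal
$\alpha\in(0,1]$ such that a positive harmonic function $h$ on $B_{r'}$ satisfies
$\osc_{B_r}h\le C(r/r')^\alpha\inf_{B_r}h$ for $2r\le r'$.

\smallskip
{\bf E3} (Meyers \cite{Mey}).\quad Let $\Omega$ be a fixed ball or annulus and
let $\ep$ be small. If $\Delta w=\dv F$ in $\Omega$ and $w|_{\pr\Omega}=0$, then
$\|\nab w\|_{L^6(\Omega)}\le C\|F\|_{L^6(\Omega)}$. If $u$ is harmonic in
$\Omega$ and $\Omega'\Subset\Omega$ is fixed, then
$\|\nab u\|_{L^6(\Omega')}\le C\|\nab u\|_{L^2(\Omega)}$.

\section{Curvature energy estimates along causal curves}

By a \emph{causal curve} we mean a $C^1$ curve $t\mapsto\gamma(t)\in\Si$ with
$|\dot\gamma|_{g(t)}\le n(t,\gamma(t))$.

\begin{proposition}\label{prop:energy}
For $t_1\le t_2$,
\[
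\log\EE(t_2)\le\log\EE(t_1)
+C\sup_\gamma\int_{t_1}^{t_2}\big(b(t)+|\nab n|(t,\gamma(t))\big)\,dt ,
\]
where the supremum is over all causal curves.
\end{proposition}

\begin{proof}
Let $\mathbf Q$ be the Bel--Robinson tensor. It is divergence free, and it is
nonnegative on future causal vectors \cite[\S7.1]{CK}. Hence the current
\[
\mathbf P^\alpha=-\mathbf Q^\alpha{}_{\beta\gamma\delta}
\T^\beta\T^\gamma\T^\delta=q\T^\alpha+S^\alpha,
\]
with $S$ tangent to the leaves and $q=\mathbf Q(\T,\T,\T,\T)=|\R|^2$, satisfies
\[
|S|\le q,\qquad |\D_\alpha\mathbf P^\alpha|\le C(|k|+|\nab\log n|)\,q .
\]
For a constant $\beta>0$ let $Y=nS/(q+\beta)$. This vector field is smooth and
$|Y|\le n$. Since $\D_\alpha\T^\alpha=-\tr k$,
\[
(\pr_t+\mathcal L_Y)\big((q+\beta)\,dv_g\big)
=n\,\D_\alpha(\mathbf P+\beta\T)^\alpha\,dv_g
\le C(b+|\nab n|)(q+\beta)\,dv_g .
\]
The flow lines of $Y$ are causal curves. Apply Gronwall's inequality along each
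of them, integrate over $\Si$, and let $\beta\to0$.
\end{proof}

\section{Estimates on a flat leaf}\label{sec:leaf}

\subsection{Scalar curvature of almost Euclidean metrics}
The first lemma is an integrated form of the formulas in \cite{Stern,MW,AMO}.

\begin{lemma}\label{lem:stern}
Let $g$ be a smooth metric on a closed ball $\overline\Omega\subset\mathbb R^3$.
Let $G$ be its Dirichlet Green's function with pole $z$, and put
$v=|\nab G|^{1/2}$. If $0\le\eta\in C_c^\infty(0,\infty)$, then $v$ is locally
in $H^1$ on the set $\{\eta(G)>0\}$, and
\begin{equation}\label{eq:stern}
\int\eta(G)\big(6|\nab v|^2+Rv^2\big)dv_g
\le2\int\eta''(G)\,v^6\,dv_g+8\pi\int_0^\infty\eta(s)\,ds .
\end{equation}
Equality holds if $g$ is Euclidean and $z$ is the center of $\Omega$.
\end{lemma}

\begin{proof}
Let $w_\beta=(|\nab G|^2+\beta)^{1/2}$. Bochner's formula gives
$\Delta w_\beta\ge-|\Ric||\nab G|$. Since $\Delta\eta(G)=\eta''(G)|\nab G|^2$,
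Fatou's lemma yields
\begin{equation}\label{eq:fatou}
\int_{\{\nab G\ne0\}}\eta(G)\,\Delta|\nab G|
\le\lim_{\beta\to0}\int\eta(G)\,\Delta w_\beta=\int\eta''(G)\,v^6 .
\end{equation}
Where $\nab G\ne0$, let $K$ be the Gauss curvature of the level set of $G$.
Stern's identity, which combines the Bochner and Gauss equations, and the Kato
inequality $|\nab^2G|^2\ge\frac32|\nab|\nab G||^2$ give
\[
2\Delta|\nab G|=\frac{|\nab^2G|^2}{|\nab G|}+(R-2K)|\nab G|
\ge6|\nab v|^2+Rv^2-2K|\nab G| .
\]

Every regular level set $\{G=s\}$, $s>0$, is connected. Indeed, by the maximum
principle each component of its complement contains either $z$ or a collar of
$\pr\Omega$, while $j$ disjoint closed surfaces cut $\Omega$ into $j+1$ pieces.
Hence $\int_{\{G=s\}}K\le4\pi$.

Apply the coarea formula and Sard's theorem to the left side of
\eqref{eq:fatou}, whose integrand is bounded below. We obtain \eqref{eq:stern}
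with the first integral taken over $\{v>0\}$. This bounds the Lipschitz functions
$(v-\beta)_+$ in $H^1_{loc}(\{\eta(G)>0\})$ uniformly in $\beta$. So $v$ belongs
to that space, and $\nab v=0$ almost everywhere on $\{v=0\}$. In the Euclidean
radial case every step is an equality.
\end{proof}

\begin{lemma}\label{lem:capacity}
For each $\delta>0$ the following holds if $\ep$ is small enough. If $g$ is
smooth and almost Euclidean on $B_{10}$, and $R\ge-\ep$, then there is
$\phi\in H^1(B_2)$ with
\[
\|\phi-1\|_{H^1(B_2)}^2+\int_{B_2}(R+\ep)\phi^2\,dx\le\delta .
\]
\end{lemma}

\begin{proof}
Suppose that this fails for metrics $g_j$ with $\ep_j\to0$. Take $|z|=3$ and
$\Omega=B_6(z)$, so that $\overline B_2\subset\Omega\setminus\{z\}$. Let $G_j$
and $G$ be the Green's functions of $\Omega$ with pole $z$, for $g_j$ and for the
Euclidean metric. Let $v_j$ and $v$ be as in Lemma \ref{lem:stern}.

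By {\bf E1}, Caccioppoli's inequality and {\bf E3}, the $G_j$ are bounded in
$W^{1,6}_{loc}(\Omega\setminus\{z\})$. For $f\in C_c^\infty(\Omega)$ we have
$\int G_jf\,dv_{g_j}=w_j(z)$, where $-\Delta_{g_j}w_j=f$ and
$w_j|_{\pr\Omega}=0$. By {\bf E3}, $w_j$ converges uniformly to the Euclidean
solution. Hence $G_j\to G$ locally uniformly in $\Omega\setminus\{z\}$.
Caccioppoli's inequality for $G_j-G$ and interpolation improve this to
convergence in $W^{1,3}_{loc}$. In particular $v_j\to v$ in $L^6_{loc}$.

Choose $0\le\eta\in C_c^\infty(0,\infty)$ equal to $1$ near $G(\overline B_2)$.
For large $j$ the functions $\eta(G_j)$ are supported in a fixed compact subset
of $\Omega\setminus\{z\}$. This follows from {\bf E1} near $z$, and from the
maximum principle near $\pr\Omega$. The right side of \eqref{eq:stern} for $g_j$
thus converges to its Euclidean value. By the equality case,
\[
\limsup_{j\to\infty}\int\eta(G_j)\big(6|\pr v_j|^2+(R_j+\ep_j)v_j^2\big)dx
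\le6\int\eta(G)|\pr v|^2dx .
\]
Both terms on the left are nonnegative. Moreover
$\eta(G_j)^{1/2}\pr v_j$ converges weakly to $\eta(G)^{1/2}\pr v$ in
$L^2(\{\eta(G)>0\})$. So this convergence is strong, and the integral of the
second term tends to zero. Since $v$ is smooth and positive on $\overline B_2$,
the function $\phi=v_j/v$ has the required property for large $j$. This is a
contradiction.
\end{proof}

\subsection{A Morrey estimate for $k$}

\begin{proposition}\label{prop:morrey}
Let $\Si_t$ be $r_0$-flat. In every flat chart, for all $y\in\mathbb R^3$ and
$s>0$,
\begin{equation}\label{eq:morrey}
\int_{B_s(y)\cap B_{r_0/2}}|k|^{3/2}dx\le Cs^{3/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $M$ be the supremum of $r^{-3/2}\int_{\mathcal B}|k|^{3/2}dv_g$ over all
geodesic balls $\mathcal B$ of radius $r\le r_0/20$. It is finite, because $k$ is
bounded on $\Si_t$. For $s\le r_0$, the set $B_s(y)\cap B_{r_0/2}$ is covered by
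$C$ geodesic balls of radius $s/20$. Hence \eqref{eq:morrey} holds for all $s$
with $CM$ in place of $C$, and it remains to bound $M$.

Take such a ball $\mathcal B$ and the flat chart at its center. Then
$\mathcal B\subset B_{2r}$. Rescale $2r$ to $1$. The chart now contains $B_{10}$,
and $|k|^2=R+(2rt)^2\le R+\ep$. In particular $R\ge-\ep$. Let $\phi$ be given by
Lemma \ref{lem:capacity}.

The measure $d\mu=|k|^{3/2}\mathbf 1_{B_2}dx$ satisfies
$\mu(B_s(y))\le CMs^{3/2}$. Summing over dyadic $s$ gives
$\int|x-y|^{-5/4}d\mu(x)\le CM$ for all $y\in B_2$. If $f\in H^1(B_2)$ and
$F=|f|+|\pr f|$, then by Cauchy--Schwarz, for almost every $x\in B_2$,
\[
f(x)^2\le C\Big(\int_{B_2}\frac{F(y)\,dy}{|x-y|^2}\Big)^2
\le C\int_{B_2}\frac{F(y)^2\,dy}{|x-y|^{5/4}} .
\]
Therefore $\int f^2d\mu\le CM\|f\|_{H^1}^2$, a simple case of Adams' trace
inequality. Taking $f=1-\phi$ and using $|k|^{3/2}\le1+|k|^2$, we get
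\[
\int_{B_1}|k|^{3/2}dx\le2\int_{B_2}(1+R+\ep)\phi^2dx+2\int(1-\phi)^2d\mu
\le C+C\delta M .
\]
Thus $M\le C+C\delta M$. We fix $\delta$ so that $C\delta\le1/2$.
\end{proof}

\subsection{Estimates for the lapse}

\begin{proposition}\label{prop:lapse}
Let $\Si_t$ be $r_0$-flat. In every flat chart, for $0<2r\le r'\le r_0/2$,
\begin{gather}
\osc_{B_r}n\le C(r/r')^\alpha\inf_{B_r}n+Cr'b,\label{eq:osc}\\
r^{-3/2}\|\nab n\|_{L^2(B_r)}\le Cr^{-1}\osc_{B_{2r}}n+Cb .\label{eq:cacc}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{eq:basic}, \eqref{eq:morrey} and H\"older's inequality,
\begin{equation}\label{eq:lapn}
\int_{B_s(y)\cap B_{r_0/2}}|\Delta n|\,dx\le Cbs^2\qquad(0<s\le r_0).
\end{equation}
Let $h>0$ be the harmonic function on $B_{r'}$ with the boundary values of $n$.
By {\bf E1} and a dyadic sum of \eqref{eq:lapn}, $|n-h|\le Cr'b$ on $B_{r'}$. Now
{\bf E2} gives \eqref{eq:osc}.

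Next multiply $\Delta n$ by $\chi^2(n-\inf_{B_{2r}}n)$, where $\chi$ is a cutoff
between $B_r$ and $B_{2r}$, and integrate by parts. Using \eqref{eq:lapn},
\[
\int_{B_r}|\nab n|^2\le Cr\big(\osc_{B_{2r}}n\big)^2+Cbr^2\osc_{B_{2r}}n ,
\]
which gives \eqref{eq:cacc}.
\end{proof}

The next bound loses a power of the energy. It will enter the energy estimate
only inside a logarithm.

\begin{corollary}\label{cor:crude}
On every leaf, $|\nab n|\les b+\EE n$.
\end{corollary}

\begin{proof}
Use the harmonic chart of radius $r=r(t)$ from Corollary \ref{cor:flat}, centered
at the given point. By \eqref{eq:osc},
$\bar n:=\sup_{B_{r/4}}n\le C(n(0)+rb)$. On $B_{r/4}$ we have
$|\Delta n|\le(b\bar n)^{1/2}|k|^{3/2}+1$, and
$\|k\|_{L^6}^{3/2}\les r^{-3/4}$ by \eqref{eq:L2}. In this chart
$\Delta=g^{ij}\pr_i\pr_j$, with H\"older coefficients. The interior $W^{2,4}$
estimate \cite[Theorem 9.11]{GT} and Sobolev's inequality give
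\[
|\nab n(0)|\le Cr^{-1}\bar n+Cr^{1/4}\|\Delta n\|_{L^4(B_{r/4})}
\les r^{-1}\bar n+(b\bar n/r)^{1/2}+1\les r^{-1}n(0)+b .\qedhere
\]
\end{proof}

\section{Gradient estimate for harmonic functions}\label{sec:harm}

In this section we fix an $r_0$-flat slab $J\times\Si$, one of its flat charts,
and a time $\bar t\in J$. Let $L=10C_1$, with $C_1$ from {\bf E1}. We call an
interval $I\subset J$ containing $\bar t$ \emph{$r$-admissible} if
\[
\int_I\inf_{B_{2Lr}}n(t)\,dt\ge\frac r2 .
\]
For such an interval we put
\[
\omega(I,r)=\int_I\Big(b(t)+r^{-1}\osc_{B_{2Lr}}n(t)\Big)dt .
\]

\begin{proposition}\label{prop:grad}
There is a universal $\kappa_0\in(0,1/2]$ with the following property. Let
$\rho\le r_0/2$. Suppose that for every $r\le\rho/4L$ there is an
$r$-admissible interval $I_r$ with
\begin{equation}\label{eq:hyp}
\omega(I_r,r)\le\kappa_0(r/\rho)^{\alpha/2}.
\end{equation}
Then, for $\rho'\le\rho$, every $g(\bar t)$-harmonic function $u$ on $B_{\rho'}$
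satisfies
\[
|\nab u(0)|\le \frac C{\rho'}\sup_{B_{\rho'}}|u| .
\]
\end{proposition}

The hypothesis persists when $\rho$ is decreased. By Caccioppoli's inequality it
is therefore enough to take $u$ harmonic near $\overline B_\rho$ and to prove
\begin{equation}\label{eq:goal}
\sup_{0<s\le\rho}e(s)\le Ce(\rho),\qquad\text{where}\quad
e(s)=s^{-3}\int_{B_s}|\nab u|^2dv_{g(\bar t)} .
\end{equation}

\subsection{Averages along the Green's function}
Let $G$ be the Green's function of $(B_\rho,g(\bar t))$ with pole $0$. Fix a
smooth nondecreasing function $\Psi$, equal to $0$ on $(-\infty,1]$ and to $1$ on
$[2,\infty)$. Define
\[
m(r)=\int_{B_\rho}|\nab u|^2\;r\Psi'(rG)\,|\nab G|^2\,dv_{g(\bar t)} .
\]
Let $r\le\rho/4L$. Rescale $r$ to $1$, replacing $G$ by $rG$ and $u$ by $u/r$.
This preserves $e$, $m$ and $\omega$. By {\bf E1} and the choice of $L$,
\begin{equation}\label{eq:G}
G\ge5\ \text{ for }|x|\le2/L,\qquad G\le1/5\ \text{ for }|x|\ge L/2 .
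\end{equation}
Let $A=\{1/L<|x|<L\}$. By {\bf E1}, Caccioppoli's inequality and {\bf E3},
\begin{equation}\label{eq:L6}
\|\nab G\|_{L^6(A)}\le C,\qquad \|\nab u\|_{L^6(B_L)}^2\le Ce(2L).
\end{equation}

\begin{lemma}\label{lem:compare}
For $r\le\rho/4L$ we have $m(r)\le Ce(2Lr)$ and $e(r/L)^2\le Cm(r)\,e(Lr)$.
\end{lemma}

\begin{proof}
Rescale $r$ to $1$. The first bound follows from \eqref{eq:G} and \eqref{eq:L6}.
For the second, note that $\Psi(G)$ equals $1$ on $B_{1/L}$ and is supported in
$B_L$. Let $\bar u$ be the mean of $u$ on $B_L$. Since $\Delta u=0$,
\[
\int\Psi(G)|\nab u|^2=-\int(u-\bar u)\,\Psi'(G)\,\nab G\cdot\nab u
\le C\|u-\bar u\|_{L^2(B_L)}\,m(1)^{1/2}.
\]
Now apply Poincar\'e's inequality.
\end{proof}

\subsection{Bochner's formula averaged in time}
The next lemma is where the evolution equation for $k$ is used.

\begin{lemma}\label{lem:mono}
If $r\le\rho/4L$ and $I$ is $r$-admissible, then
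\[
m(r/2)\le m(r)+C\,\omega(I,r)\,e(2Lr).
\]
\end{lemma}

\begin{proof}
Rescale $r$ to $1$, and write $e=e(2L)$, $\omega=\omega(I,1)$ and
\[
N(t)=\inf_{B_{2L}}n(t),\qquad O(t)=\osc_{B_{2L}}n(t).
\]
By \eqref{eq:morrey} and \eqref{eq:cacc}, for $t\in I$,
\begin{equation}\label{eq:kn}
\|k\|_{L^{3/2}(B_L)}\le C,\qquad \|\nab n\|_{L^2(B_L)}\le C(O+b).
\end{equation}

\emph{Step 1: extension to other times.} Let $u_t$ be the $g(t)$-harmonic
function on $B_L$ equal to $u$ on $\pr B_L$. Let $G_t$ be the $g(t)$-harmonic
function on $A$ equal to $G$ on $\pr A$. Both are smooth in $(t,x)$, and they
agree with $u$ and $G$ at $t=\bar t$. Applying {\bf E3} to $u_t-u$ and $G_t-G$,
we see that $u_t$ and $G_t$ also satisfy \eqref{eq:L6}.

Write $a^{ij}=\sqrt{\det g}\,g^{ij}$ and let a dot denote $\pr_t$. Then
\[
\pr_i(a^{ij}\pr_j\dot u_t)=-\pr_i(\dot a^{ij}\pr_ju_t),\qquad
|\dot a^{ij}|\le Cb,\qquad \dot u_t|_{\pr B_L}=0,
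\]
and likewise for $G_t$. By {\bf E3} and the embedding
$W^{1,6}_0\subset L^\infty$,
\begin{equation}\label{eq:dot}
\|\nab\dot u_t\|_{L^6(B_L)}\le Cb\,e^{1/2},\qquad
\|\nab\dot G_t\|_{L^6(A)}+\|\dot G_t\|_{L^\infty(A)}\le Cb .
\end{equation}
In particular $|G_t-G|\le C\int_Jb\le C\ep\le1/2$, for small $\ep$.

Let $\Phi(s)=\int_0^s\big(\Psi(s')-\Psi(s'/2)\big)ds'$. This function is
nonnegative, vanishes for $s\le1$, and is constant for $s\ge4$. Put
$\zeta_t=\Phi(G_t)$ on $A$ and $\zeta_t=\Phi(4)$ on $\overline B_{1/L}$. By
\eqref{eq:G}, $\zeta_t$ is smooth, nonnegative and compactly supported in $B_L$.
Also $\Delta\zeta_t=\Phi''(G_t)|\nab G_t|^2$. Define, using the metric $g(t)$,
\[
D(t)=\int|\nab u_t|^2\,\Delta\zeta_t\,dv_g,\qquad
Z(t)=\int\zeta_t\,k(\nab u_t,\nab u_t)\,dv_g .
\]
Since $\Phi''(s)=\Psi'(s)-\frac12\Psi'(s/2)$, we have $D(\bar t)=m(1)-m(1/2)$.
So we must show that $D(\bar t)\ge-C\omega e$.

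\emph{Step 2: time derivatives.} Differentiate under the integral, and use
$|\pr_tg|\le2b$, \eqref{eq:L6}, \eqref{eq:dot} and H\"older's inequality. This
gives
\begin{equation}\label{eq:Ddot}
|D'|\le Cb\,e .
\end{equation}
In the same way, using also \eqref{eq:kn} and the exponents
$\frac23+\frac16+\frac16=1$,
\begin{equation}\label{eq:Zdot}
\Big|Z'-\int\zeta_t\,(\pr_tk)(\nab u_t,\nab u_t)\,dv_g\Big|\le Cb\,e .
\end{equation}
Finally $N|k|\le n|k|\le b$ on $B_L$, so
\begin{equation}\label{eq:NZ}
N|Z|\le Cb\,e .
\end{equation}

\emph{Step 3: Bochner's formula at a fixed time.} We drop the subscript $t$.
Multiply $\frac12\Delta|\nab u|^2=|\nab^2u|^2+\Ric(\nab u,\nab u)$ by $n\zeta$
and integrate by parts:
\begin{multline*}
\int n\zeta\big(|\nab^2u|^2+\Ric(\nab u,\nab u)\big)\\
=\frac12\int|\nab u|^2\big(n\Delta\zeta+\nab n\cdot\nab\zeta\big)
-\frac12\int\zeta\,\nab n\cdot\nab|\nab u|^2 .
\end{multline*}
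Since $\Delta u=0$, we also have
\[
\int\zeta\,\nab^2n(\nab u,\nab u)
=-\int(\nab\zeta\cdot\nab u)(\nab n\cdot\nab u)
-\frac12\int\zeta\,\nab n\cdot\nab|\nab u|^2 .
\]
The last terms cancel when we subtract. Discarding $n\zeta|\nab^2u|^2\ge0$, we
find
\[
\frac12\int n|\nab u|^2\Delta\zeta\ge
\int\zeta\,(n\Ric-\nab^2n)(\nab u,\nab u)-\frac32\int|\nab n||\nab\zeta||\nab u|^2 .
\]
By \eqref{eq:kn} and \eqref{eq:L6}, the last integral is at most $C(O+b)e$. On
the left we may replace $n$ by $N$ with an error of at most $COe$. By
\eqref{eq:basic} and \eqref{eq:kn}, we may replace $n\Ric-\nab^2n$ by $\pr_tk$
with an error of at most $Cb\,e$. In view of \eqref{eq:Zdot},
\begin{equation}\label{eq:key}
\tfrac12N(t)D(t)\ge Z'(t)-C\big(b(t)+O(t)\big)e .
\end{equation}

\emph{Step 4: averaging.} Let $\nu=\int_IN\,dt\ge1/2$, and put
\[
\xi(t)=\nu^{-1}\int_{\inf I}^tN\,dt',\qquad \chi=\xi(1-\xi).
\]
Then $0\le\chi\le1$, and $\chi$ vanishes at both ends of $I$. Moreover
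$|\chi'|\le2N$ and $\int_I\chi N\,dt=\nu/6$. Multiply \eqref{eq:key} by $\chi$,
integrate by parts in $t$, and use \eqref{eq:NZ}:
\[
\int_I\chi ND\,dt\ge-2\int_I\chi'Z\,dt-C\omega e\ge-C\omega e .
\]
Since $\nu/6\ge1/12$, there is a time $t\in I$ with $D(t)\ge-C\omega e$. By
\eqref{eq:Ddot} the same bound, with a larger $C$, holds at $\bar t$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:grad}}
Let $e_*=\sup_{0<s\le\rho}e(s)$, which is finite because $u$ is smooth. Put
$\rho_j=2^{-j}\rho/4L$. Lemmas \ref{lem:compare} and \ref{lem:mono} and the
hypothesis \eqref{eq:hyp} give, for all $j\ge0$,
\[
m(\rho_j)\le m(\rho_0)+Ce_*\sum_{i\ge0}\omega(I_{\rho_i},\rho_i)
\le Ce(\rho)+C\kappa_0e_* .
\]
By Lemma \ref{lem:compare} again,
$e(\rho_j/L)^2\le Ce_*\big(e(\rho)+\kappa_0e_*\big)$. For each $s\le\rho$, either
$e(s)\le Ce(\rho)$ or $e(s)\le8e(\rho_j/L)$ for some $j$. Hence
\[
e_*^2\le Ce_*\,e(\rho)+C\kappa_0e_*^2 .
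\]
For small $\kappa_0$ this gives \eqref{eq:goal}. \qed

\section{The lapse along a causal curve}

Let $[t_1,t_2]\times\Si$ be an $r_0$-flat slab and let $\gamma$ be a causal curve
in it. For $t_1<t\le t_2$ define
\[
\sigma(t)=\int_{t_1}^tn(t',\gamma(t'))\,dt',\qquad
b^*(t)=\sup_{t_1\le t'<t}\frac1{\sigma(t)-\sigma(t')}\int_{t'}^tb\,dt'' .
\]
In the variable $\sigma$, the function $b^*$ is the one-sided Hardy--Littlewood
maximal function of $b/n$. By continuity, $b^*\ge b/n$ along $\gamma$.

\begin{proposition}\label{prop:point}
For every $\theta\in(0,1/2]$ we have, along $\gamma$,
\begin{equation}\label{eq:point}
|\nab n|\le C\theta^\alpha n\Big(b^*+\frac1\sigma\Big)
+\frac C\theta\Big(b+\frac n{r_0}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Fix $\bar t>t_1$ and use the flat chart of the slab centered at $\gamma(\bar t)$.
Set
\[
\ell=\min\big(1/b^*(\bar t),\ \sigma(\bar t),\ \theta r_0\big),\qquad
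\rho=\kappa\ell ,
\]
where $\kappa\le1/4L$ is a small universal constant to be chosen.

We first check the hypothesis of Proposition \ref{prop:grad}. For $r\le\rho/4L$
let $I_r=[t_r,\bar t]$, where $\sigma(\bar t)-\sigma(t_r)=r$. By the definition
of $b^*$,
\[
\int_{I_r}b\,dt\le r/\ell .
\]
Since $\gamma$ is causal, it stays in $B_{2r}$ during $I_r$. So
$\inf_{B_{2Lr}}n(t)\le n(t,\gamma(t))$ for $t\in I_r$. Apply \eqref{eq:osc} with
the radii $2Lr$ and $r'=(r\ell)^{1/2}$, which satisfy $4Lr\le r'\le r_0/2$.
Integrating over $I_r$,
\[
\omega(I_r,r)\le\frac r\ell+C\Big(\frac r\ell\Big)^{\alpha/2}
+C\,\frac{r'}r\cdot\frac r\ell\le C\kappa^{\alpha/2}\Big(\frac r\rho\Big)^{\alpha/2}.
\]
For small $\kappa$ this is \eqref{eq:hyp}. The interval $I_r$ is also
$r$-admissible, because
\[
\int_{I_r}\inf_{B_{2Lr}}n\,dt\ge r-\int_{I_r}\osc_{B_{2Lr}}n\,dt
\ge r(1-\kappa_0).
\]

From now on we work at time $\bar t$, where $b\le n(0)/\ell$. The estimate
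\eqref{eq:osc} with the radii $\rho$ and $\kappa^{1/2}\ell$ gives
$\osc_{B_\rho}n\le C\kappa^{\alpha/2}n(0)\le n(0)/2$ for small $\kappa$. This
fixes $\kappa$. On $B_\rho$ we now have
\[
|\Delta n|\le b^2/n+1\le3b/\ell .
\]

Let $h_j$ be the harmonic function on $B_{2^{-j}\rho}$ with the boundary values
of $n$. By {\bf E1}, $|n-h_j|\le C4^{-j}\rho\,b$. Proposition \ref{prop:grad},
applied to $h_0-n(0)$ and to $h_{j+1}-h_j$, gives
\[
|\nab h_0(0)|\le C\rho^{-1}\osc_{B_\rho}n,\qquad
|\nab(h_{j+1}-h_j)(0)|\le C2^{-j}b .
\]
Moreover $\nab h_j(0)\to\nab n(0)$. This is only a qualitative statement, and it
follows from the usual interior gradient estimate for the smooth metric
$g(\bar t)$. Summing over $j$,
\[
|\nab n(0)|\le C\rho^{-1}\osc_{B_\rho}n+Cb .
\]
Finally, \eqref{eq:osc} with the radii $\rho$ and $\rho/\theta\le r_0/2$ bounds
the right side by $C\theta^\alpha n(0)/\rho+Cb/\theta$. Since
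$1/\rho\le C\big(b^*+1/\sigma+1/(\theta r_0)\big)$, this proves
\eqref{eq:point}.
\end{proof}

\begin{corollary}\label{cor:log}
Let $\bar\EE=\sup_{[t_1,t_2]}\EE$. For every $\theta\in(0,1/2]$ and every causal
curve $\gamma$ in the slab,
\[
\int_{t_1}^{t_2}|\nab n|(t,\gamma(t))\,dt
\le C\theta^\alpha\log\bar\EE+\frac{C'}{\theta r_0},
\]
where $C$ is universal and $C'\les1$.
\end{corollary}

\begin{proof}
By Corollary \ref{cor:crude}, $|\nab n|\le a(b+\bar\EE n)$ for a constant
$1\le a\les1$. Let $f=C\theta^\alpha(b^*+1/\sigma)$, with the constant $C$ of
\eqref{eq:point}. Combining the two bounds, we have along $\gamma$
\[
|\nab n|\le n\min(f,a\bar\EE)+\Big(a+\frac C\theta\Big)b+\frac{Cn}{\theta r_0}.
\]
The time integral of the last two terms is $\les1/(\theta r_0)$.

Since $\int(b/n)\,d\sigma=\int b\,dt\le1$, the weak type $(1,1)$ inequality shows
that the set $\{f>\lambda\}$ has $d\sigma$-measure at most
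$C\theta^\alpha/\lambda$. Hence
\[
\int\min(f,a\bar\EE)\,n\,dt=\int\min(f,a\bar\EE)\,d\sigma
\le\sigma(t_2)+C\theta^\alpha\int_1^{a\bar\EE}\frac{d\lambda}\lambda .
\]
As $\sigma(t_2)\les1$ and $\log a\les1$, the claim follows.
\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Let $[t_1,t_2]\subset[t_0,t_*)$ satisfy $\int_{t_1}^{t_2}b\,dt\le\ep/4$. By
Corollary \ref{cor:flat} the slab is $r_0$-flat with $1/r_0\les\EE(t_1)$. The
supremum $\bar\EE$ of $\EE$ on $[t_1,t_2]$ is finite, because the solution is
smooth there. Proposition \ref{prop:energy} and Corollary \ref{cor:log} give
\[
\log\bar\EE\le\log\EE(t_1)+C\theta^\alpha\log\bar\EE+\frac{C'}{\theta r_0},
\]
with $C$ universal and $C'\les1$. Choose $\theta$ so that
$C\theta^\alpha\le1/2$. Then
\[
\log\bar\EE\les\EE(t_1).
\]
Any interval $[t_0,t]$ with $t<t_*$ is a union of at most
$1+4\ep^{-1}\int_{t_0}^{t_*}b\,dt\les1$ intervals of this kind. By induction,
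$\EE(t)\les1$ on $[t_0,t_*)$.

We next bound the lapse from below. The function $w=1/n$ satisfies
\[
\Delta w=-|k|^2w+w^2+2n^{-3}|\nab n|^2 .
\]
Integrating over $\Si_t$ gives $\int w^2\le\int|k|^2w$. Thus
$\|w\|_{L^2}\le\|k\|_{L^4}^2\les1$ by \eqref{eq:L2}. Also $\Delta w\ge-|k|^2w$,
and the potential $|k|^2$ is bounded in $L^2$. Since $2>3/2$, the local
boundedness theorem for subsolutions \cite[Theorem 4.1]{HL} applies in the charts
of Corollary \ref{cor:flat}, whose radius is now $\gtrsim1$. It gives $w\les1$,
which completes the proof of \eqref{eq:ap1}.

It follows that $|k|\le b/n\les b$. By Corollary \ref{cor:crude}, also
$|\nab\log n|\les b/n+1\les b$. Since $b\les1+\|n\kh\|_{L^\infty}$, this is
\eqref{eq:ap2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Integrate \eqref{eq:ap2} in time and apply Theorem \ref{thm:wang}.
\end{proof}

\section{Maximal foliations}\label{sec:max}

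Consider now a smooth vacuum space-time foliated by maximal leaves $\Si_t$,
$0\le t<t_*<\infty$, with $n\to1$ at infinity. We assume that the leaves are
complete and asymptotically flat as in \cite{CK,Par}, uniformly on compact
subintervals of $[0,t_*)$. In particular $b$ is continuous, $\EE$ is locally
bounded, and $k(t)\in H^1\cap L^\infty$.

\begin{theorem}\label{thm:max}
If $\int_0^{t_*}\|nk(t)\|_{L^\infty}dt<\infty$, then the norms $\|\R\|_{L^2}$,
$\|\Ric\|_{L^2}$ and $\|\nab k\|_{L^2}$ are bounded on $[0,t_*)$, the volume
radius of the leaves is bounded below, and
$\int_0^{t_*}\|\nab n(t)\|_{L^\infty}dt<\infty$.
\end{theorem}

\begin{proof}
Here $\tr k=0$, $R=|k|^2$ and $\Delta n=|k|^2n$. So $0<n\le1$, and
\eqref{eq:basic} holds. The metrics $g(t)$ are again uniformly equivalent. This
gives the bound on the volume radius and the Sobolev inequality
$\|k\|_{L^6}\les\|\nab k\|_{L^2}$, so \eqref{eq:L2} holds too.

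In the proof of Proposition \ref{prop:energy}, integrate over a compact subset of
$\Si_{t_2}$. Its preimage under the flow of $Y$ lies in a compact set independent
of $\beta$. We may thus let $\beta\to0$ and then exhaust $\Si_{t_2}$.

Sections \ref{sec:leaf} to 6 do not use compactness, apart from the boundedness
of $k$ on each leaf. They apply as written, with $\tr k=0$. The first paragraph
of the proof of Theorem \ref{thm:apriori} then gives $\EE\les1$, and Corollary
\ref{cor:crude} gives $|\nab n|\les b$.
\end{proof}

According to \cite[Theorem 2.2 and Remark 1.2]{KRS}, the time of smooth existence
of a maximal development depends only on $\|\Ric\|_{L^2}$, $\|\nab k\|_{L^2}$ and
the volume radius of the initial leaf. Theorem \ref{thm:max} therefore supplies
exactly the bounds under which that result continues the solution beyond $t_*$.
It also answers affirmatively the question raised in \cite[\S1.2]{Par}.

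\section{Appendix}

We recall the proof of \eqref{eq:L2}, following \cite[\S8]{KR} and keeping track
of the mean curvature $\tau=\tr k$. Since $\dv\kh=0$, integration by parts gives
\[
\frac12\int|\nab_i\kh_{jl}-\nab_j\kh_{il}|^2
=\int\Big(|\nab\kh|^2+3\Ric_{ij}\kh^{il}\kh_l^j-\frac12R|\kh|^2\Big).
\]
By the Codazzi equation, the left side is at most $C\int|\R|^2$. By the Gauss
equation,
\[
\Ric=\kh^2+O\big(|\R|+|\tau||\kh|+\tau^2\big),\qquad R=|\kh|^2-\tfrac23\tau^2 .
\]
A traceless symmetric $3\times3$ matrix satisfies $\tr\kh^4=\frac12|\kh|^4$. So
the quartic terms add up to $|\kh|^4$, and Young's inequality gives
\[
\int\big(|\nab k|^2+|k|^4+|\Ric|^2\big)\le C\int\big(|\R|^2+\tau^4\big)\les\EE .
\]
The bound for $\|k\|_{L^6}$ follows from Sobolev's inequality applied to $|k|$.

\end{document}
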